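\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Bulk Universality for Stationary Entries]{Bulk Universality for Full and Band Matrices with Stationary Entries}
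\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a real symmetric matrix filled with a stationary random field has the local eigenvalue statistics of the GOE under three qualitative assumptions: the field is mixing, it has finite variance, and a single value is not determined by all the others. No rate of decay of correlations, no higher moment and no density is required. The result covers full matrices and band matrices of proportional width. It consists of the convergence of the empirical gap distribution, a delocalization bound and, whenever a limiting spectral distribution exists, convergence to the sine process in measure with respect to the energy. We deduce it from a theorem on \emph{resamplable} ensembles, which needs no stationarity. Examples include Ising and Curie-Weiss entries at every temperature, the critical one included.
\end{abstract}
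\keywords{correlated entries, stationary random fields, band matrices, bulk universality}
\subjclass[2020]{60B20, 60G60}
\maketitle

\section{Introduction}

The subject of this paper is the local eigenvalue statistics of random matrices with correlated entries. Our point of departure is the work of Catalano, Fleermann and Kirsch \cite{CFK}, which continues \cite{SSB}, \cite{HKW} and \cite{FKK}. These papers ask how much dependence Wigner's theory can tolerate, and they answer on the global scale. In \cite{CFK}, the limit of the empirical spectral distribution (ESD) is found for band matrices and for matrices with a weight on each diagonal, the main examples being Curie-Weiss spins with $\beta\leq1$ and weakly correlated Gaussians. The global limit is not universal, since it changes with the weights and, in general, with the correlations. What is expected to be universal is the spacing of neighboring eigenvalues, which should be that of the Gaussian orthogonal ensemble (GOE). We prove this for entries taken from any mixing stationary field of finite variance in which one value is not a function of the others.

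Let us review what is known. On the global scale no decay rate is needed: a limiting spectral distribution exists for all square integrable functionals of an i.i.d.\ field \cite{BMP}, see also \cite{CHS}, \cite{PP}. On the local scale, universality was proved for finite range or rapidly decaying correlations in \cite{AEK1}, \cite{Che}, \cite{AEK2}, and for polynomial decay in \cite{EKS}, \cite{EHR}. These works, like the recent mesoscopic results in \cite{EL}, assume moments of all orders and summability conditions on the correlations. For Curie-Weiss entries there is a local semicircle law \cite{FKK2}. For band matrices with independent entries, universality was shown in \cite{BEYY} for proportional width and in \cite{YY}, \cite{ER} for much narrower bands. Matrices filled with the critical Ising model, whose correlations are far from summable, were studied numerically in \cite{SSM}. We are not aware of a previous theorem on their local statistics.

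The paper has two parts. Section~\ref{sec:stat} states our main result, Theorem~\ref{thm:stat}, with examples and counterexamples. Section~\ref{sec:res} contains the more general Theorem~\ref{thm:res} and all proofs, apart from two lemmata in the appendices. We identify the limit through the characterization of the sine process by its loop equations, due to Bourgade and Huang \cite{BH}. The strategy of deriving these equations from an equidistribution property of eigenvectors is found in \cite{BH} and \cite{GHW}, where it rests on quantitative local laws and cumulant expansions. Neither is available here, and there is no Dyson equation. Instead, we integrate by parts with an exchangeable pair in the sense of Stein \cite{Stein}. This produces a matrix $B$ which acts like Voiculescu's conjugate variable \cite{Voi}. We prove quantum ergodicity for $B$ on the global scale, in the spirit of Shnirelman's theorem and of \cite{AS}. We then obtain delocalization from the argument behind the $L\log L$ theorem of M.~Riesz \cite{Koosis}. As in \cite{AW}, the energy is random throughout.

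The results have limits. They involve an average over the gaps or over the energy and give no rates, so they do not contain the finer conclusions of \cite{EKS}, \cite{EHR} for the models treated there. We do not treat bands of width $o(n)$, nor models in which each entry is determined by the others, such as matrices with repeated blocks.

\section{Matrices with entries from a stationary field}\label{sec:stat}
\subsection{Setup and Results}
Let $X_n$ be a real symmetric random $n\times n$ matrix with eigenvalues $\lambda_1\leq\dots\leq\lambda_n$, real orthonormal eigenvectors $u_i$ and ESD $\sigma_n$. We write $[n]=\{1,\dots,n\}$ and
\[
M_n(z)=\int\frac{d\sigma_n(\lambda)}{\lambda-z},\qquad \Xi_{n,E}=\sum_i\delta_{n(\lambda_i-E)} .
\]
A sequence $\eta_n>0$ is \emph{mesoscopic} if $\eta_n\to0$ and $n\eta_n\to\infty$. We denote by $\Sine(r)$ the bulk point process of the GOE with intensity $r$. For $f:\R^k\to\R$, we let $\mathrm{GOE}(f)$ be the mean of $f$, evaluated at $k$ consecutive gaps, under the Palm measure of $\Sine(1)$.

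\begin{definition}
The sequence $(X_n)_n$ \emph{belongs to the GOE class} if the following holds.
\begin{enumerate}
\item[(U1)] Let $\eta_n$ be mesoscopic and $\mathsf s_i=\frac n\pi\Im M_n(\lambda_i+i\eta_n)\,(\lambda_{i+1}-\lambda_i)$. Then for all $k$ and all bounded continuous $f:\R^k\to\R$,
\[
\frac1n\sum_{i=1}^{n-k}f(\mathsf s_i,\dots,\mathsf s_{i+k-1})\longrightarrow \mathrm{GOE}(f)\quad\text{in probability}.
\]
\item[(U2)] The eigenvectors are delocalized, in the sense that
\[
\lim_{t\to\infty}\limsup_{n\to\infty}\ \E\,\frac1n\sum_{i,x\in[n]}u_i(x)^2\,\one\{nu_i(x)^2>t\}=0 .
\]
\item[(U3)] If $\sigma_n$ converges weakly in probability to a deterministic measure, then this measure has a density $\rho$, and
\begin{gather*}
\E\int\Big|\tfrac1\pi\Im M_n(E+i\eta_n)-\rho(E)\Big|\,dE\to0,\\
\int\big|\E f(\Xi_{n,E})-\E f(\Sine(\rho(E)))\big|\,\rho(E)\,dE\to0
\end{gather*}
for all mesoscopic $\eta_n$ and all bounded, vaguely continuous $f$.
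\end{enumerate}
\end{definition}

Note that (U1) and (U2) do not presuppose convergence of $\sigma_n$.

Let $Z=(Z_e)_{e\in\Z^2}$ be a real stationary random field, with shifts $T^e$. It is \emph{mixing} if $\Prob(A\cap T^eA')\to\Prob(A)\Prob(A')$ as $|e|\to\infty$ for all events $A,A'$. We call it \emph{non-deterministic} if $Z_0$ is not almost surely equal to a function of $(Z_e)_{e\neq0}$. A \emph{weight} is a bounded function $\sw:[0,1]\to\R$ such that $|\sw|$ is bounded away from zero on a neighborhood of $0$. Following \cite{CFK}, we consider
\begin{equation}\label{eq:X}
X_n(x,y)=X_n(y,x)=\frac1{\sqrt n}\,\sw\Big(\frac{y-x}n\Big)Z_{(x,y)},\qquad 1\leq x\leq y\leq n .
\end{equation}
The choice $\sw\equiv1$ gives full matrices. The weights $\one_{[0,c]}$ and $\one_{[0,c]\cup[1-c,1]}$ give non-periodic and periodic band matrices.

\begin{theorem}\label{thm:stat}
Let $Z$ be stationary, mixing and non-deterministic with $\E Z_0^2<\infty$, and let $\sw$ be a weight. Then the matrices \eqref{eq:X} belong to the GOE class.
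\end{theorem}

\begin{remark}
The field need not be centered. The proof is unchanged if $Z_{(x,y)}$ is replaced by $Z_{(x,y)}+Z_{(y,x)}$ in \eqref{eq:X}, or if a deterministic symmetric matrix $A_n$ with $\tr A_n^2=O(n)$ is added.
\end{remark}

\subsection{Examples}
\subsubsection{The Ising model.}
The plus state of the ferromagnetic Ising model on $\Z^2$ is extremal, hence mixing, at every positive temperature. Given the other spins, each spin takes both values with positive probability. So Theorem~\ref{thm:stat} applies, also at the critical point, where correlations decay like $|e|^{-1/4}$. The plus state is a functional of an i.i.d.\ field \cite{HJL}, so for $\sw\equiv1$ the hypothesis of (U3) holds by \cite{BMP}.

\subsubsection{Gaussian fields with long memory.}
A stationary Gaussian field with spectral density $f$ is mixing. By Kolmogorov's interpolation formula it is non-deterministic if $1/f$ is integrable. No upper bound on $f$ is needed, so the covariances may decay arbitrarily slowly.

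\subsubsection{Two counterexamples.}
Mixing cannot be replaced by ergodicity. Put independent signs on one of the two checkerboard sublattices, chosen by a fair coin, and zeros on the other. With probability $1/2$, the full matrix $X_n$ is a direct sum of two independent Wigner matrices. Its local limit is then a superposition of two sine processes, and (U1) fails.

Non-determinism cannot be omitted either. The Gaussian field whose spectral density is the indicator of $[-1,1]^2\subseteq[-\pi,\pi]^2$ is mixing, but by the description of the limit in \cite{CHS}, \cite{PP}, its limiting spectral distribution has an atom at $0$.

\section{Resamplable ensembles}\label{sec:res}
\subsection{Setup and Results}
Let $X_n=X_n(\omega)$ be a function of a random element $\omega$ of a standard Borel space, which may depend on $n$. Constants $C,c>0$ never depend on $n$. A \emph{resampling on} $I\subseteq[n]$ assigns to each two-element set $e=\{x,y\}\subseteq I$ a random element $\omega^e$ such that $(\omega,\omega^e)$ is exchangeable and
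\[
X_n(\omega)-X_n(\omega^e)=n^{-1/2}\delta_eV_e,\qquad V_e=\be_x\be_y^T+\be_y\be_x^T,\qquad|\delta_e|\leq C .
\]
We take the $\omega^e$ to be conditionally independent given $\omega$, and we set
\[
\Delta_eF=F(\omega)-F(\omega^e),\qquad \xi_e=\E[\delta_e\,|\,\omega],\qquad d_e=\tfrac12\E[\delta_e^2\,|\,\omega].
\]
A uniformly bounded family $(f_e)_e$ of functions of $\omega$ is \emph{stable} if for every $\epsilon>0$ there is a family $(\tilde f_e)_e$ with
\[
\limsup_n\frac1{n^2}\sum_e\E|f_e-\tilde f_e|^2\leq\epsilon,\qquad \sup_n\frac1{n^2}\sum_{e,e'}\E|\Delta_{e'}\tilde f_e|^2<\infty .
\]
By truncation, $\tilde f_e$ may be given the same bound as $f_e$. No relation between $\epsilon$ and the supremum is required.

\begin{definition}
The ensemble $(X_n)_n$ is \emph{resamplable} if
\begin{enumerate}
\item[(R1)] $\E\tr X_n^2\leq Cn$,
\end{enumerate}
and if $[n]=I_1\cup\dots\cup I_r$ with $r$ fixed and $\#(I_j\cap I_{j+1})\geq cn$ for $j<r$, where each $I=I_j$ carries a resampling with the following properties.
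\begin{enumerate}
\item[(R2)] For some constant $\kappa>0$, and with $d_{xx}=\kappa$, the operator norm of the matrix $(d_{xy}-\kappa)_{x,y\in I}$ is $o(n)$ in $L^2$.
\item[(R3)] The families $(\xi_e)_e$ and $(d_e)_e$ are stable.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:res}
Every resamplable ensemble belongs to the GOE class.
\end{theorem}

\subsection{Examples}
Given a weight, we take $I_j=\{x: j-1<(r+1)x/n\leq j+1\}$. We choose $r$ so large that $\sw_e:=\sw((y-x)/n)$ satisfies $|\sw_e|\geq c$ whenever $x<y$ lie in a common $I_j$. We identify $e=\{x,y\}$ with the site $(x,y)$.

\subsubsection{Stationary fields.}
\begin{proof}[Proof of Theorem~\ref{thm:stat}]
We show that the ensemble is resamplable with $\omega=Z$. Condition (R1) is clear. Let $Z'_e$ be a conditionally independent copy of $Z_e$, given the rest of the field. As $Z$ is non-deterministic, $\Prob(0<|Z_0-Z_0'|\leq L)>0$ for some $L$. If $|Z_e-Z'_e|\leq L$, replace $Z_e$ by $Z_e'$ with probability $c^2/\sw_e^2$. In all other cases do nothing. This is a resampling, and
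\[
\xi_e=c^2\sw_e^{-1}\,\xi\circ T^e,\qquad d_e=d\circ T^e
\]
for bounded functions $\xi,d$ of the field, where $\kappa:=\E d>0$. Approximating $\xi$ and $d$ in $L^2$ by bounded functions of finitely many coordinates gives (R3).

For (R2), first consider the full $N\times N$ array $A=(d\circ T^{(x,y)}-\kappa)_{x,y}$. Split it into strips $A_j$ of $h$ consecutive rows, so that $\|A\|^2\leq\sum_j\|A_jA_j^T\|$. By the ergodic theorem for $T^{(0,1)}$, the matrix $N^{-1}A_jA_j^T$ converges in $L^1$ to the $h\times h$ Toeplitz matrix of $\varrho(k)=\operatorname{Cov}(d,d\circ T^{(k,0)})$. By stationarity,
\[
\limsup_{N}N^{-2}\,\E\|A\|^2\leq h^{-1}\sum_{|k|<h}|\varrho(k)|,
\]
and this tends to $0$ as $h\to\infty$ by mixing. Now cut the symmetric matrix in (R2) into $h^2$ blocks of side about $\#I/h$. Each off-diagonal block has norm $o(n)$ by what we just proved, and the block-diagonal part has norm $O(n/h)$. So (R2) holds, and Theorem~\ref{thm:res} applies.
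\end{proof}

\subsubsection{Spin systems at any temperature.}
Let $\omega\in\{\pm1\}^{[n]^2}$ have a strictly positive law. Define the local fields $h_e$ by $\Prob(\omega_e=\pm1\,|\,\text{other spins})\propto\exp(\pm h_e)$, and let $\mathsf F_e$ flip the spin at $e$.

\begin{corollary}
Assume $|h_e|\leq C$ and $\sum_{e,e'}\E|h_e-h_e\circ\mathsf F_{e'}|^2\leq Cn^2$. Then, for every weight, the matrices \eqref{eq:X} with $\omega$ in place of $Z$ belong to the GOE class.
\end{corollary}
\begin{proof}
Let $p_e\geq p_0>0$ be the conditional probability of the current value of $\omega_e$. Flip this spin with probability $c^2p_0/(\sw_e^2p_e)$. This move is reversible. Both $\xi_e$ and $d_e=2c^2p_0/p_e$ are uniformly Lipschitz functions of $(\omega_e,h_e)$, which gives (R3). With $\kappa=4c^2p_0$, the variable $A_e=d_e-\kappa$ has mean zero given the other spins. Hence
\[
|\E A_{e_1}A_{e_2}A_{e_3}A_{e_4}|\leq C\sum_{j=2}^4\E|A_{e_j}-A_{e_j}\circ\mathsf F_{e_1}| .
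\]
Two distinct edges lie on $O(n)$ cycles of length four, and there are $O(n^3)$ degenerate cycles. By Cauchy-Schwarz, $\E\tr A^4\leq C(n^4\cdot n\cdot n^2)^{1/2}=o(n^4)$, which gives (R2).
\end{proof}

The corollary covers the Curie-Weiss ensembles of \cite{CFK}, now for all $\beta>0$. It also covers every Ising model with bounded external field and couplings satisfying $\sum_{e'}|J_{ee'}|\leq C$, whatever their signs and geometry.

\subsection{Proof of Theorem~\ref{thm:res}}
Section~\ref{sec:global} proves quantum ergodicity. Section~\ref{sec:meso} proves (U2) and a local law. Section~\ref{sec:micro} derives the loop equations, and Section~\ref{sec:end} concludes with the following result. For holomorphic $f$, write $f[w,v]=(f(w)-f(v))/(w-v)$, extended holomorphically to $w=v$. Nevanlinna functions are extended to $\C\setminus\R$ by reflection.

\begin{theorem}[Bourgade and Huang {\cite[Theorem 1.5]{BH}}, case $\beta=1$]\label{thm:BH}
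Let $s$ be a random Nevanlinna function whose representing measure is a locally finite point configuration, and let $s(w)$ have moments of all orders. Assume that for all $k\geq0$ and $w,w_1,\dots,w_k\in\C\setminus\R$,
\[
\E\Big[\big(s(w)^2+1+s'(w)\big)\prod_{j}s(w_j)+2\sum_{j}\partial_{w_j}s[w,w_j]\prod_{l\neq j}s(w_l)\Big]=0 .
\]
Then the configuration has the law of $\Sine(1/\pi)$.
\end{theorem}

We drop the index $n$ and write $G(z)=(X-z)^{-1}$, $\av A=n^{-1}\tr A$, $\|A\|_2^2=\av{A^*A}$ and $\hat A_{ij}=u_i^TAu_j$. It is enough to find, within any subsequence, a further one along which the claims hold, so we pass to subsequences freely.

Call $J\subseteq[n]$ \emph{admissible} if it is a union of atoms of the partition generated by $I_1,\dots,I_r$, and let $\Pi_J$ be the coordinate projection. By Lemma~\ref{lem:reduction} we may assume that for all admissible $J$,
\begin{equation}\label{eq:det}
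\sigma_n^J:=\frac1n\sum_i|\Pi_Ju_i|^2\delta_{\lambda_i}\to\mu_J\quad\text{weakly in probability, with $\mu_J$ deterministic.}
\end{equation}
Let $M_J=\av{\Pi_JG}$ and $m_J$ be the Stieltjes transforms of $\sigma_n^J$ and $\mu_J$. For real $E$, put $m_J(E)=m_J(E+i0)$ and $\rho_J(E)=\pi^{-1}\Im m_J(E)$. The index $J=[n]$ is omitted.

Fix $I=I_j$ and write $\Pi=\Pi_I$. From now on, $x$ is uniform on $I$ and the energy $E$ is standard Cauchy distributed. They are independent of everything else, and $\Prob$ and $\E$ include them. Let $B$ be the symmetric matrix with entries $\xi_{yy'}/(\kappa\sqrt n)$ for distinct $y,y'\in I$, and zero otherwise. Its rows have bounded Euclidean norm. Let $D_x$ be diagonal, with entries $d_{xy}/\kappa$ for $y\in I$ and zero otherwise. With $\theta_e=\delta_e/(2\kappa)$, exchangeability gives the integration by parts formula
\begin{equation}\label{eq:ibp}
\E[B_eF]=n^{-1/2}\,\E[\theta_e\Delta_eF],\qquad \E[\theta_e\delta_e\,|\,\omega]=d_e/\kappa .
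\end{equation}

\subsubsection{Quantum ergodicity.}\label{sec:global}
An \emph{observable} is a real matrix $A$ with $\|A\|_2\leq C$ which depends on $\omega$ and on independent auxiliary variables that are not resampled. It is \emph{regular} if $\sum_e\E\|\Delta_eA\|_2^2$ is bounded in $n$. By (R3), $B$ and $D_x$ can be approximated in the seminorm $\limsup_n(\E\|\cdot\|_2^2)^{1/2}$ by regular symmetric observables with the same support and the same bound on the entries. Let $D_\pm$ be diagonal, with independent random signs on $I$ and zeros elsewhere.

\begin{lemma}\label{lem:two}
Let $D$ be $\Pi_J$ with $J\subseteq I$ admissible, or $D_x-\Pi$, or $D_\pm$. Put $m_D=m_J$ in the first case and $m_D=0$ in the others. Let $A$ be regular, let $z_1,z_2\in\C\setminus\R$ be fixed, and put $G_k=G(z_k)$ and $W=G_1AG_2$. Then
\[
\E\big[\av{DBW}+m_I(z_1)\av{DW}+m_D(z_2)\av{\Pi W}\big]=r_n(z_1,z_2)+o(1),
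\]
where, with $e=\{y,y'\}$,
\[
r_n(z_1,z_2)=n^{-3/2}\sum_{y\neq y'\in I}\E\big[\theta_eD_{y'y'}\,(G_1(\Delta_eA)G_2)_{yy'}\big].
\]
\end{lemma}
\begin{proof}
We have $\av{DG_2}\to m_D(z_2)$ in $L^2$. In the three cases this follows from \eqref{eq:det}, from (R2) and from the independence of the signs. So it suffices to prove the formula with $M_I(z_1)$ and $\av{DG_2}$ in place of their limits. Then all terms are continuous in $D$ for the above seminorm, and we may assume that $D$ is regular. By \eqref{eq:ibp},
\[
\E\av{DBW}=n^{-3/2}\sum_{y\neq y'}\E[\theta_e\Delta_e(D_{y'y'}W_{yy'})].
\]
The terms containing $\Delta_eD$ total $O(n^{-1/2})$, by exchangeability and Cauchy-Schwarz. With a superscript $e$ denoting evaluation at $\omega^e$,
\[
\Delta_eW=G_1(\Delta_eA)G_2+(W-G_1^eAG_2^e)+O(n^{-1/2}\|\Delta_eA\|_{\HS}).
\]
The first term gives $r_n$, and the last one totals $O(n^{-1/2})$. For the middle term, the resolvent identity gives
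\[
G_1^eAG_2^e=(1+n^{-1/2}\delta_eG_1^eV_e)\,W\,(1+n^{-1/2}\delta_eV_eG_2^e).
\]
So its $(y,y')$ entry is
\[
-n^{-1/2}\delta_e\big((G_1)_{yy}W_{y'y'}+W_{yy}(G_2)_{y'y'}+(G_1+G_2)_{yy'}W_{yy'}\big)+O\Big(n^{-1}\max_{k,l\in e}|W_{kl}|\Big).
\]
Since $\|W\|_2\leq C$, only the first two products contribute in the limit. By \eqref{eq:ibp} they carry the coefficient $-n^{-2}D_{y'y'}d_e/\kappa$. By (R2) we may replace $d_e/\kappa$ by $1$.
\end{proof}

For observables $A',A$, consider the real measures $\E\,n^{-1}\sum_{i,j}\hat A'_{ji}\hat A_{ij}\delta_{(\lambda_i,\lambda_j)}$ on $\R^2$. Their total variation is at most $\E\|A'\|_2\|A\|_2$. We need only countably many observables, so we may assume that these measures have vague limits $\vartheta^{A',A}$. Restrict $\vartheta^{A',A}$ to the diagonal, and let $[A',A]\in L^1(\R)$ be the density of the absolutely continuous part. This bracket is real and bilinear, it is continuous in our seminorm, and it is symmetric on symmetric observables. Also, $[\Pi_J,1]=\rho_J$.

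\begin{lemma}\label{lem:bracket}
The measure $\mu$ has the density $\rho$, and $\rho_I>0$ almost everywhere on $\mathcal S:=\{\rho>0\}$. Put
\[
q=\rho_I/\rho,\qquad b=-2q\Re m_I\qquad\text{on }\mathcal S,
\]
and $q=b=0$ elsewhere. If $(A,c_A)$ is one of the pairs $(\Pi,q)$, $(B,b)$, $(D_x-\Pi,0)$, $(D_\pm,0)$, then $[A,1]=c_A\rho$ and $[A,A]=c_A^2\rho$ almost everywhere on $\mathcal S$.
\end{lemma}
\begin{proof}
\underline{Step 1: One resolvent.} Take $A=1$ in Lemma~\ref{lem:two}, so that $r_n=0$. Let $n\to\infty$, multiply by $-z_2$ and let $z_2\to i\infty$. This gives
\begin{equation}\label{eq:one}
\lim_n\E\av{\Pi_JBG(z)}=-m_I(z)m_J(z),\qquad J\subseteq I\text{ admissible}.
\end{equation}
The left side is the Stieltjes transform of a finite real measure. This measure is absolutely continuous with respect to $\mu_J$, because $|\av{\Pi_JBf(X)}|\leq C\|f(X)\Pi_J\|_2$.

For $J=I$, Lemma~\ref{lem:aux}~a) now shows that $m_I(\cdot+i\eta)$ is bounded in $L^{3/2}_{\rm loc}$, uniformly in $\eta>0$. So $\mu_I$ is absolutely continuous. As this holds for each $I_j$, the same is true of $\mu$.

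Next let $\mu_J\neq0$. Almost everywhere on $\{\rho_J=0\}$, \eqref{eq:one} gives $0=\Im(m_Im_J)=\pi\rho_Im_J$. The boundary values of $m_J$ vanish only on a null set, so $\{\rho_I>0\}=\{\rho_J>0\}$ up to null sets. Taking $J=I_j\cap I_{j+1}$, we see that all the sets $\{\rho_{I_j}>0\}$ agree, and hence agree with $\mathcal S$.

\noindent\underline{Step 2: Two resolvents.} In this step $E$ is a deterministic variable and $z=E+i\eta$. The kernel
\[
k_\eta(\lambda,\lambda')=\int\frac{\eta\,dE}{|\lambda-z||\lambda'-z|}
\]
is at most $\pi$, and it tends to $0$ as $\eta\downarrow0$ if $\lambda\neq\lambda'$. Splitting $\vartheta^{A',A}$ into its diagonal and off-diagonal parts, we get
\begin{equation}\label{eq:diag}
\eta\lim_n\E\av{A'G(z)AG(\bar z)}\to\pi[A',A](E)\quad\text{locally in measure as }\eta\downarrow0 .
\end{equation}
For a function $\varphi$ with $|\varphi|\leq1$, the map $A'\mapsto\int\varphi(E)\,\eta\,G(z)A'G(\bar z)\,dE$ multiplies $\hat A'_{ij}$ by a number of modulus at most $k_\eta(\lambda_i,\lambda_j)$. Applied to $\Delta_eA$, it therefore yields a matrix whose $(y,y')$ entry is bounded by
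\[
\|\Delta_eA\|_{\HS}\Big(\sum_{i,j}k_\eta(\lambda_i,\lambda_j)^2u_i(y)^2u_j(y')^2\Big)^{1/2}.
\]
For regular $A$ we have $\sum_e\E\|\Delta_eA\|_{\HS}^2\leq Cn$. So Cauchy-Schwarz gives
\[
\limsup_n\int\eta\,|r_n(z,\bar z)|\,dE\leq C\Big(\iint k_\eta^2\,d\mu\,d\mu\Big)^{1/2}.
\]
This vanishes as $\eta\downarrow0$, since $\mu$ has no atoms. By Lemma~\ref{lem:two} and \eqref{eq:diag},
\[
[DB,A]+m_I[D,A]+\overline{m_D}\,[\Pi,A]=0\quad\text{almost everywhere}.
\]
Taking the imaginary part, and for $D=\Pi$ the real part, we find
\begin{equation}\label{eq:rel}
\Im m_I\,[D,A]=\Im m_D\,[\Pi,A],\qquad [B,A]=-2\Re m_I\,[\Pi,A].
\end{equation}
By approximation, \eqref{eq:rel} also holds for $A=B$ and $A=D_x-\Pi$.

The first relation proves the claim for $D_x-\Pi$ and $D_\pm$. A deterministic $A$ is regular for every $I_j$. For such $A$, the first relation with $J=I_j\cap I_{j+1}$ shows that the ratio $[\Pi_{I_j},A]/\rho_{I_j}$ on $\mathcal S$ does not depend on $j$. Using it once more for each atom $J$ and summing, we see that this ratio equals $[1,A]/\rho$. For $A=\Pi$ this reads $[\Pi,\Pi]=q^2\rho$. Finally, the second relation gives $[B,1]=b\rho$ and $[B,B]=4(\Re m_I)^2[\Pi,\Pi]=b^2\rho$.
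\end{proof}

Below, $q,b,\rho,m$ and $m_I$ without argument are evaluated at the random energy $E$.

\begin{lemma}\label{lem:QE}
\begin{enumerate}[a)]
\item $\E\,n^{-1}\sum_i|u_i^T(D_x-\Pi)u_i|\to0$.
\item Let $L$ be fixed and $P=\one\{|X-E|\leq L/n\}$. Then $\sum_{y\in I}P_{yy}^2$, $\|P(\Pi-q)P\|$ and $\|P(D_x-q)P\|$ tend to $0$ in probability.
\item Let $z=E+\eta_nw$, where $\eta_n\downarrow0$ and $w\in\C\setminus\R$ is fixed. Then, in probability,
\[
M_I(z)-m_I-q\,(M(z)-m)\to0,\qquad \av{BG(z)}+m_I^2-b\,(M(z)-m)\to0 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(A,c_A)$ be as in Lemma~\ref{lem:bracket}. By Cauchy-Schwarz, $\vartheta^{A,1}\ll\mu$, so $\vartheta^{A,1}=c_A\mu$. Moreover $c_A\in L^2(\mu)$. Choose $\tilde c\in C^1_c(\R)$ close to $c_A$ both in $L^2(\mu)$ and in probability, with $\tilde c=0$ if $c_A=0$. Put $A^\circ=A-\tilde c(X)$.

The diagonal part of $\vartheta^{A^\circ,A^\circ}$ is $(c_A-\tilde c)^2\mu+\vartheta_0$ with $\vartheta_0\perp\mu$. Given $\epsilon>0$, choose $\varphi\in C_c(\R)$ with $0\leq\varphi\leq1$ and $\int(1-\varphi)\,d\mu+\int\varphi\,d\vartheta_0\leq\epsilon$. Then
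\[
\limsup_n\E\,\frac1n\sum_{|\lambda_i-\lambda_j|\leq2L/n}\varphi(\lambda_i)\,|\hat A^\circ_{ij}|^2\leq\|c_A-\tilde c\|^2_{L^2(\mu)}+\epsilon .
\]
If $A\neq B$, then $\|A^\circ\|$ is bounded, so the factor $\varphi$ can be removed at a cost $O(\epsilon)$. In $n^{-1}\sum_i\varphi(\lambda_i)|\hat A^\circ_{ii}|$ it can always be removed at a cost $O(\sqrt\epsilon)$. Integrating over $E$ for the second bound, we obtain
\begin{equation}\label{eq:QE}
\begin{aligned}
\limsup_n\E\,\frac1n\sum_i|\hat A^\circ_{ii}|&\leq\|c_A-\tilde c\|_{L^2(\mu)},\\
\limsup_n\E\|PA^\circ P\|^2_{\HS}&\leq2L\,\|c_A-\tilde c\|^2_{L^2(\mu)}\qquad(A\neq B).
\end{aligned}
\end{equation}
This gives a). It also gives b), because $\|P(\tilde c(X)-\tilde c(E))\|\to0$, and because $\sum_{y\in I}P_{yy}^2$ is the average of $\|PD_\pm P\|_{\HS}^2$ over the signs.

For c), write
\[
\av{AG(z)}-\tilde c(E)M(z)=\av{A^\circ G(z)}+\int\frac{\tilde c(\lambda)-\tilde c(E)}{\lambda-z}\,d\sigma_n(\lambda).
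\]
The first term on the right is small in probability, by \eqref{eq:QE} and Lemma~\ref{lem:aux}~a). In the second, the integrand is uniformly bounded and $\mu$ has no atoms. So it converges in probability to $\tilde m(E+i0)-\tilde c(E)m$, where $\tilde m$ is the Stieltjes transform of $\tilde c\mu$. Now let $\tilde c\to c_A$, using Lemma~\ref{lem:aux}~a) and the tightness of $M(z)$. The Stieltjes transform of $c_A\mu$ is $m_I$ for $A=\Pi$, and by \eqref{eq:one} it is $-m_I^2$ for $A=B$.
\end{proof}

\begin{lemma}\label{lem:entries}
Let $K_j=k_j(n(X-E))$ for $j=1,2$, where $|k_j(t)|\leq C/(1+|t|)$. Let $D\in\{\Pi,D_x\}$. Then, in probability,
\[
\sum_{y\in I}|(K_1)_{yy}|^2\to0,\qquad n\max_{y\in I}|(K_1)_{xy}|^2\to0,\qquad n\,(K_1(D-q)K_2)_{xx}\to0 .
\]
\end{lemma}
\begin{proof}
Integration over $E$ gives $\E\,n|K_j\be_x|^2\leq C$ and
\[
\E\|K_j(1-P)\|_{\HS}^2+\E\,n|K_j(1-P)\be_x|^2\leq C/L .
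\]
So we may replace $K_j$ by $K_jP$ with $L$ large. Since $|(K_1P)_{yy}|\leq CP_{yy}$ and $|(K_1P)_{xy}|^2\leq|K_1\be_x|^2P_{yy}$, all three claims follow from Lemma~\ref{lem:QE}~b).
\end{proof}

\subsubsection{Delocalization and the local law.}\label{sec:meso}
We now resample only within row $x$. Sums over $y$ run over $I\setminus\{x\}$, and $\Delta_y,\delta_y,\theta_y$ refer to the pair $\{x,y\}$. Put
\[
h=X\be_x,\qquad\beta=B\be_x,\qquad g(z)=G_{xx},\qquad a(z)=(BG)_{xx}.
\]
Then $|\beta|\leq C$ and $\E|h|^2\leq C$. Let $R(z)$ be the resolvent of the minor without row and column $x$, padded with zeros. The Schur complement formulas read
\begin{equation}\label{eq:schur}
\begin{gathered}
R=G-g^{-1}G\be_x\be_x^TG,\qquad -1/g=Q:=z-X_{xx}+h^TRh,\\
G_{xy}=-g\,(Rh)_y,\qquad a=-g\,\beta^TRh .
\end{gathered}
\end{equation}
In particular, $|\av{A(G-R)}|\leq\|A\|/(n|\Im z|)$. By Lemma~\ref{lem:aux}~a), the variables $M$, $M_I$, $g$, $a$ and $Q$ at $z=E+w$ are tight, uniformly in $n$ and in bounded non-real $w$.

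Let $\Gamma$ be a linear combination of values of $R$. Then $\Delta_y\Gamma=0$ and $\Delta_y(\Gamma h)_y=n^{-1/2}\delta_y\Gamma_{yy}$. So \eqref{eq:ibp} and exchangeability give, for bounded $\Phi$, the exact identity
\begin{equation}\label{eq:row}
\E\big[(\beta^T\Gamma h-\av{D_x\Gamma})\,\Phi\big]=n^{-1/2}\,\E\sum_y\theta_y\,(\Gamma h)_y\,\Delta_y\Phi .
\end{equation}
It holds for each fixed $E$ and $x$. In the next three lemmata, $\eta=\eta_n$ is any mesoscopic sequence.

\begin{lemma}\label{lem:Y}
Let $Y(z)=\beta^TR(z)h-M_I(z)$. Then $\E|\Im Y(E+i\eta)|\to0$, and $Y(E+i\eta)\to0$ in probability.
\end{lemma}
\begin{proof}
Let $\tilde B$ be a regular approximation of $B$ with error $\epsilon$, and put $\tilde\beta=\tilde B\be_x$ and $\psi_y=\Delta_y\tilde\beta$. Let $\Gamma=\Im R(E+i\eta)$ and $\gamma(\psi)=\psi^T\Gamma\psi$. Then $0\leq\Gamma\leq1/\eta\leq n$ and $\int\Gamma\,dE\leq\pi$. We apply \eqref{eq:row} with
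\[
\Phi=\frac U{1+\gamma(h)+|U|},\qquad U=\tilde\beta^T\Gamma h-\av{\Pi\Gamma}.
\]
By Lemma~\ref{lem:QE}~a), both $\beta^T\Gamma h-\av{D_x\Gamma}$ and $\Im Y$ differ from $U$ by $O(\epsilon)+o(1)$ in $L^1$. Next,
\begin{align*}
\Delta_yU&=\psi_y^T\Gamma h+n^{-1/2}\delta_y(\Gamma\tilde\beta-\Gamma\psi_y)_y,\\
\Delta_y\gamma(h)&=2n^{-1/2}\delta_y(\Gamma h)_y-n^{-1}\delta_y^2\Gamma_{yy},
\end{align*}
and $|\Delta_y\Phi|\leq2(|\Delta_yU|+|\Delta_y\gamma(h)|)/(1+\gamma(h))$. Using $\Gamma^2\leq n\Gamma$ we get
\[
\sum_y|\Delta_y\Phi|^2\leq\frac{C\Lambda}{1+\gamma(h)},\qquad\Lambda=1+\av\Gamma+\gamma(\tilde\beta)+\sum_y\gamma(\psi_y).
\]
Since $\tilde B$ is regular, $\E\Lambda\leq C_\epsilon$. Also $|\Gamma h|^2\leq\gamma(h)/\eta$. So the right side of \eqref{eq:row} is at most $C_\epsilon(n\eta)^{-1/2}$, and $\E[U\Phi]\leq C\epsilon+o(1)$. As $\E(1+\gamma(h)+|U|)\leq C$, Cauchy-Schwarz gives $\limsup\E|U|\leq C\sqrt\epsilon$. This proves the first claim.

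The function $Y$ is the Stieltjes transform of a real measure of total variation at most $|\beta||h|+1$. Hence
\[
Y(i+i\eta)=\frac1\pi\int\frac{\Im Y(E+i\eta)}{E-i}\,dE,
\]
which tends to $0$ in $L^1$ by Cauchy-Schwarz and the first claim. Now apply Lemma~\ref{lem:aux}~b).
\end{proof}

\begin{lemma}\label{lem:UI}
With $g=g(E+i\eta)$ and $t\geq3$,
\begin{equation}\label{eq:UI}
\limsup_n\E\big[\Im g\;\one\{\Im g>t\}\big]\leq C(\log t)^{-1/3}.
\end{equation}
Moreover, (U2) holds.
\end{lemma}
\begin{proof}
Realize $E$ as the exit point from the upper half-plane of an independent planar Brownian motion $(z_s)_s$ started at $i$, with exit time $\tau$. Evaluated at $z_s+i\eta$, the functions $g$, $M_I$, $Y$ and $\gamma(\psi)=\psi^T(\Im R)\psi$ become martingales. They are bounded, given $\omega$ and $x$. Fix $\epsilon\in(0,1)$. Let $\tau_1$ be the first time at which $\Im M_I\leq\epsilon$, let $\tau_2$ be the first time at which $|g|=t$, and put $S=\min(\tau,\tau_1,\tau_2)$. At time $0$ we have $|g|\leq1$.

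By Lemma~\ref{lem:Y} and Doob's inequality, $\sup_s|\Im Y|\leq\epsilon/2$ with probability $1-o(1)$. If this happens and $S>0$, then at time $S$
\[
\frac{\epsilon^2}4\leq(\beta^T(\Im R)h)^2\leq\gamma(\beta)\gamma(h),\qquad\text{so}\qquad|g|=\frac1{|Q|}\leq\frac1{\gamma(h)}\leq\frac{4\gamma(\beta)}{\epsilon^2}.
\]
Since $|g_S|\leq t$ in any case, optional stopping gives $\E|g_S|\leq C\epsilon^{-2}+o(1)$. We apply optional stopping once more, to
\[
\Im\big[(g+i)\log(g+i)\big]=(1+\Im g)\log|g+i|+\Re g\,\arg(g+i).
\]
The first summand is nonnegative, and the second is at most $\pi|g|$ in modulus. Hence
\[
\E[\Im g_S\,\one\{|g_S|=t\}]\leq C\epsilon^{-2}/\log t+o(1).
\]
If $\Im g_\tau>t$, then $|g_S|=t$ or $\tau_1<\tau$. By the martingale property, the first event contributes at most the last bound to \eqref{eq:UI}. The time $\tau_1$ does not depend on $x$, and the average of $g$ over $x$ is $(n/\#I)M_I$. So the second event contributes at most $C\epsilon$. The choice $\epsilon=(\log t)^{-1/3}$ proves \eqref{eq:UI}.

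For (U2), it suffices to treat thresholds $t_n\to\infty$ with $t_n\leq n$. Take $\eta=\sqrt{t_n}/n$. If $nu_i(x)^2>t_n$, then $\Im g(E+i\eta)>\sqrt{t_n}/2$ whenever $|E-\lambda_i|\leq\eta$. Thus
\[
\sum_{|\lambda_i|\leq L}u_i(x)^2\,\one\{nu_i(x)^2>t_n\}\leq\int_{-L-1}^{L+1}\Im g\;\one\{\Im g>\sqrt{t_n}/2\}\,dE .
\]
The mean of the right side tends to $0$ by \eqref{eq:UI}. By (R1), the eigenvalues outside $[-L,L]$ contribute $O(L^{-2})$. Summing over $I_1,\dots,I_r$ gives (U2).
\end{proof}

\begin{lemma}\label{lem:local}
$(M(E+i\eta)-m)\,\one\{E\in\mathcal S\}\to0$ in probability.
\end{lemma}
\begin{proof}
All resolvents are taken at $E+i\eta$. By \eqref{eq:schur} and Lemma~\ref{lem:Y}, $a+gM_I=-gY\to0$ in probability. We wish to average this over $x$. The real parts are not known to be uniformly integrable, so we use the holomorphic cutoff $\chi=it/(g+it)$.

We have $|\chi g|\leq t$, and $\E|\chi a|^2\leq Ct$ by Lemma~\ref{lem:aux}~c). Moreover, $M_I$ is tight and does not depend on $x$. So for fixed $t$, the $x$-average of $\chi(a+gM_I)$ tends to $0$ in probability.

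We claim that for $f\in\{a,g\}$, the $x$-average of $(1-\chi)f$ tends to $0$ in probability as $n\to\infty$ and then $t\to\infty$. Its value at $i+i\eta$ is $O(1/t)$. By Lemma~\ref{lem:aux}~b), it is therefore enough to show that $\E|\Im((1-\chi)f)|$ vanishes in this double limit. Distinguishing $|g|\leq t$ and $|g|>t$, we find
\begin{equation}\label{eq:tail}
|\Im((1-\chi)f)|\leq|\Im f|\,\one\{|g|>t\}+2|\chi f|\,|1-\chi| .
\end{equation}
The mean of the first term vanishes by \eqref{eq:UI}, the tightness of $g$ and the bound $(\Im a)^2\leq\Im g\cdot\beta^T(\Im G)\beta$. For the second term, note that $\Re(1-\chi)=|1-\chi|^2+|\chi|^2\Im g/t$. The mean value property, applied to $1-\chi$ and to $g$, gives
\[
t\,\E|1-\chi|^2=\E[(1-|\chi|^2)\Im g]+O(1/t).
\]
This vanishes in the double limit by \eqref{eq:UI}. As $\E|\chi f|^2\leq Ct$ by Lemma~\ref{lem:aux}~c), Cauchy-Schwarz disposes of the second term in \eqref{eq:tail}. The claim follows.

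We conclude that $\av{BG}+M_I^2\to0$ in probability. Put $u=M-m$. By Lemma~\ref{lem:QE}~c) and the definition of $b$, this means $q^2u(u+2\pi i\rho)\to0$. On $\mathcal S$ we have $q>0$ and $\Im(u+2\pi i\rho)\geq\pi\rho>0$, so $u\to0$.
\end{proof}

\subsubsection{The loop equations.}\label{sec:micro}
Let $\mathcal S_N$ be the set of energies with $\rho,q\geq1/N$ and $|E|,|m|,|m_I|\leq N$. In this subsection, the law of $E$ is changed to an arbitrary density supported on $\mathcal S_N$. The density may depend on $n$, but it is uniformly bounded. All previous convergence statements and moment bounds remain valid. The parameter $p=(q,m,m_I)$ now lies in a compact set, and we may assume $\#I/n\to\alpha>0$.

For $w\in\C\setminus\R$, put $z_w=E+w/n$ and
\[
s_n(w)=M(z_w)-\Re m,\qquad g_n(w)=g(z_w),\qquad a_n(w)=a(z_w).
\]
For $w,v$ in a compact subset of $\C\setminus\R$, the ratio $|\lambda-z_w|/|\lambda-z_v|$ is bounded uniformly in $\lambda\in\R$. Hence
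\begin{equation}\label{eq:harnack}
\begin{gathered}
|s_n(w)-s_n(v)|\leq C|\Im s_n(v)|,\qquad|g_n(w)-g_n(v)|\leq C|\Im g_n(v)|,\\
|a_n(w)-a_n(v)|^2\leq C\,\Im g_n(i)\cdot\beta^T\Im G(z_i)\beta,
\end{gathered}
\end{equation}
and likewise for derivatives. So $(p,s_n,g_n,a_n)$ is tight for locally uniform convergence. Let $(p,s,g,a)$ be a limit in law. Since $Q$ is tight, $g(v)\neq0$ almost surely. Since Lemma~\ref{lem:local} holds for every mesoscopic sequence,
\begin{equation}\label{eq:infty}
s(iT)\to i\pi\rho\quad\text{in probability as }T\to\infty .
\end{equation}
By Lemma~\ref{lem:QE}~c), $M_I(z_w)-\ell_n(w)\to0$ in probability, where $\ell_n=qs_n+\Re m_I$. We write $\ell=qs+\Re m_I$.

Let $\mathcal W\subseteq\C\setminus\R$ be finite and closed under conjugation. A \emph{test function} is a smooth, compactly supported function $\Phi$ of $p$ and of the values $s(v)\in\C$ and $g(v)\in\C\setminus\{0\}$, $v\in\mathcal W$. Using Wirtinger derivatives, set
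\[
\mathcal D_w\Phi=-2\sum_{v\in\mathcal W}\Big(\partial_vg[w,v]\,\frac{\partial\Phi}{\partial s(v)}+g(v)\,g[w,v]\,\frac{\partial\Phi}{\partial g(v)}\Big).
\]

\begin{lemma}\label{lem:rowlimit}
For every test function $\Phi$ and every $w\in\mathcal W$,
\[
\E\big[(a(w)+g(w)\ell(w)+q\,g'(w))\,\Phi\big]=\E[q\,\mathcal D_w\Phi].
\]
\end{lemma}
\begin{proof}
Let $z=z_w$ and $\zeta=E+iT_n/n$, where $T_n\to\infty$ so slowly that $T_n=o(n)$ and that the expression in Lemma~\ref{lem:QE}~a) is $o(1/T_n)$. Fix a smooth $\varphi:\R\to[0,1]$ which is $1$ on $[-1,1]$ and $0$ outside $[-2,2]$. We apply \eqref{eq:row} with $\Gamma=R(z)-R(\zeta)$ to the function $\Psi\Theta$. Here $\Psi=g_n(w)\Phi$, with $\Phi$ evaluated at $(p,s_n,g_n)$, and
\[
\Theta=\varphi(|Q(\zeta)|/L)\ \one\{|\av{\Pi R(z)}|+|\av{\Pi R(\zeta)}|\leq L\}.
\]

\noindent\underline{Step 1: The left side of \eqref{eq:row}.} We first check that $\av{(D_x-\Pi)\Gamma}\to0$ in $L^1$. With $G$ in place of $R$, this follows from the choice of $T_n$, because
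\[
\int\Big|\frac1{\lambda-z}-\frac1{\lambda-\zeta}\Big|\,dE\leq CT_n .
\]
The correction $\av{(D_x-\Pi)(G-R)}$ is $O(1/T_n)$ at $\zeta$. At $z$ it is bounded, and it tends to $0$ in probability by \eqref{eq:schur} and Lemma~\ref{lem:entries}.

Next, $(\beta^TR(\zeta)h-\av{\Pi R(\zeta)})\Theta\to0$ in probability by Lemma~\ref{lem:Y}. This variable is bounded in $L^2$ by Lemma~\ref{lem:aux}~c), since $|\beta^TRh|\leq(1+|Q|)\,|a/(g+i)|$. Finally, at $z$,
\[
g\,(\beta^TRh-\av{\Pi R})=-a-gM_I+n^{-1}(G\Pi G)_{xx}.
\]
The last two terms are bounded where $\Phi\Theta\neq0$. By Lemma~\ref{lem:QE}~c) and Lemma~\ref{lem:entries}, the left side of \eqref{eq:row} is therefore
\begin{equation}\label{eq:left}
-\E\big[(a_n(w)+g_n(w)\ell_n(w)-q\,g_n'(w))\,\Phi\Theta\big]+o(1).
\end{equation}

\noindent\underline{Step 2: Linearization.} For $C_0$ large, the event
\[
\mathcal A=\{|\av{R(z)}|+|h^T\Im R(z)h|\leq C_0\}
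\]
occurs whenever $\omega$ or one of the $\omega^{\{x,y\}}$ lies in the support of $\Psi$. Indeed, $|M(z)|$ and $|Q(z)|$ are bounded on this support. One resampling leaves $R$ unchanged, and it changes $|h^T\Im R(z)h|^{1/2}$ by at most $Cn^{-1/2}\|R(z)\|^{1/2}\leq C$. So we may work on $\mathcal A$.

By \eqref{eq:schur},
\[
g_n(v)=-\frac1{Q(z_v)},\qquad s_n(v)=\av{R(z_v)}-\Re m-\frac{Q'(z_v)}{nQ(z_v)}.
\]
Thus, on $\mathcal A$ and for a fixed minor, $\Psi$ is a function of the variables $Q(z_v)$ and $Q'(z_v)/n$ with uniformly bounded first and second derivatives. The increments of these variables are
\begin{equation}\label{eq:incr}
2n^{-1/2}\delta_y(\mathsf Rh)_y-n^{-1}\delta_y^2\,\mathsf R_{yy},\qquad\mathsf R\in\{R(z_v),\,R(z_v)^2/n\}.
\end{equation}
On $\mathcal A$, both $n^{-1}|\mathsf Rh|^2$ and $n^{-2}\|\mathsf R\|_{\HS}^2$ are bounded. Now use $(Rh)_y=-G_{xy}/g$ and $R_{yy}=G_{yy}-G_{xy}^2/g$, together with their derivatives in $z$. Lemma~\ref{lem:entries}, applied to $G/n$ and $G^2/n^2$, and the tightness of $1/g$ give
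\[
n^{-1}\max_y|(\mathsf Rh)_y|^2+n^{-2}\sum_y|\mathsf R_{yy}|^2\to0\quad\text{in probability}.
\]
Let $\partial_y$ be the derivative in the entry $X_{xy}=X_{yx}$. By Taylor's formula,
\[
\sum_y|\Delta_y\Psi-n^{-1/2}\delta_y\partial_y\Psi|^2
\]
is bounded on $\mathcal A$ and tends to $0$ in probability, while $\sum_y|\Delta_y\Psi|^2$ is bounded. By \eqref{eq:incr} with $\mathsf R=R(\zeta)$,
\[
n^{-1}|R(\zeta)h|^2+\sum_y|\Delta_y\Theta|^2\leq Cn^{-1}|R(\zeta)h|^2+Cn^{-2}\|R(\zeta)\|_{\HS}^2 .
\]
This has mean $O(1/T_n)$. It is bounded on $\mathcal A$, because $|\lambda-z|\leq C|\lambda-\zeta|$ for real $\lambda$.

\noindent\underline{Step 3: The right side of \eqref{eq:row}.} By Step 2, Cauchy-Schwarz and \eqref{eq:ibp}, the right side equals
\[
-\E\Big[\frac\Theta{n\,g_n(w)}\sum_y(D_x)_{yy}\,G_{xy}(z)\,\partial_y\Psi\Big]+o(1).
\]
Here $\partial_ys_n(v)=-2n^{-1}(G(z_v)^2)_{xy}$ and $\partial_yg_n(v)=-2g_n(v)G_{xy}(z_v)$. Adding the term $y=x$ to the resulting sums costs $O(1/n)$. By Lemma~\ref{lem:entries} and bounded convergence, we may then replace $D_x$ by $q$. Since $g_n[w,v]=n^{-1}(G(z_w)G(z_v))_{xx}$, we arrive at
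\[
-\E[\Theta\,q\,\mathcal D_w\Psi/g_n(w)]+o(1)=-\E\big[\Theta\,q\,(\mathcal D_w\Phi-2g_n'(w)\Phi)\big]+o(1).
\]
Equate this with \eqref{eq:left}. Without the factor $\Theta$, both integrands are bounded in $L^2$ by Lemma~\ref{lem:aux}~c). Also, $\Prob(\Theta\neq1)\to0$ as $L\to\infty$, uniformly in $n$. So we may drop $\Theta$ and pass to the limit in law.
\end{proof}

For a function $F$ of $p$ and of $s(v)$, $v\in\mathcal W$, define
\[
\mathcal L_wF=\big(s(w)^2+\pi^2\rho^2+s'(w)\big)F+2\sum_{v\in\mathcal W}\partial_vs[w,v]\,\frac{\partial F}{\partial s(v)} .
\]

\begin{lemma}\label{lem:loop}
If $F$ is smooth and compactly supported and $w\in\mathcal W$, then $\E\,\mathcal L_wF=0$.
\end{lemma}
\begin{proof}
\underline{Step 1: Averaging over $x$.} We claim that
\begin{equation}\label{eq:avg}
\begin{aligned}
\alpha\,\E[g(v)-g(w)\,|\,p,s]&=q\,(s(v)-s(w)),\\
\alpha\,\E[a(v)-a(w)\,|\,p,s]&=b\,(s(v)-s(w)).
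\end{aligned}
\end{equation}
The differences are integrable by \eqref{eq:harnack} and Fatou's lemma. For finite $n$, the $x$-averages of $g$ and $a$ are $n/\#I$ times $M_I$ and $\av{BG}$. In view of Lemma~\ref{lem:QE}~c), we only need uniform integrability of the differences on each event $\{|s_n(i)|\leq L\}$. Separating the eigenvectors with $nu_j(x)^2\leq t$, we see that $\Im g_n(i)$ is at most $t\Im s_n(i)$ plus a term whose mean is small for large $t$, by (U2). So $\Im g_n(i)$ is uniformly integrable on this event, and by \eqref{eq:harnack} so are the differences. This proves \eqref{eq:avg}. By \eqref{eq:harnack}, its first line may be differentiated in $v$ and $w$.

\noindent\underline{Step 2: Reduction to differences.} Let $v_1,v_2,v_3\in\mathcal W$. Let $F_1,F_2,F_3$ be smooth, compactly supported functions of $p$ and $s(v)$, $v\in\mathcal W$, such that
\begin{equation}\label{eq:constraint}
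\sum_kF_k=0,\qquad\sum_kF_k\,s(v_k)=0 .
\end{equation}
Put $\chi_t=\prod_{v\in\mathcal W}\varphi(t^{-1}\log|g(v)|)$. Apply Lemma~\ref{lem:rowlimit} to $\chi_tF_k$ at the point $v_k$, and sum over $k$. By \eqref{eq:constraint}, we may replace $a(v_k)+g(v_k)\ell(v_k)$ in this sum by
\[
a(v_k)-a(w)+(g(v_k)-g(w))\,\ell(v_k),
\]
which is integrable on the support of $F_k$. Since $\chi_t\to1$ and $|\mathcal D_{v_k}\chi_t|\leq C\Im g(i)/t$, we may let $t\to\infty$. Now condition on $(p,s)$ and multiply by $\alpha$. By \eqref{eq:avg}, the displayed expression becomes
\[
(b+q\,\ell(v_k))(s(v_k)-s(w)).
\]
This differs from $q^2(s(v_k)^2+\pi^2\rho^2)$ by an affine function of $s(v_k)$ with coefficients independent of $k$, which drops out by \eqref{eq:constraint}. The remaining terms become $q^2$ times the corresponding terms of $\mathcal L_{v_k}F_k$. Absorbing $q^2$ into the $F_k$, we have shown
\begin{equation}\label{eq:three}
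\sum_k\E\,\mathcal L_{v_k}F_k=0 .
\end{equation}

\noindent\underline{Step 3: Sending two points to infinity.} Add $\pm iT$ to $\mathcal W$, write $s_T=s(iT)$, and take $(v_1,v_2,v_3)=(w,iT,-iT)$ and
\[
F_1=F\,\varphi\Big(\frac{|s_T-i\pi\rho|}\rho\Big),\qquad F_2=-F_1\,\frac{s(w)-\overline{s_T}}{s_T-\overline{s_T}},\qquad F_3=-F_1\,\frac{s_T-s(w)}{s_T-\overline{s_T}} .
\]
These functions satisfy \eqref{eq:constraint}. On their support, $\Im s_T\geq\rho$ and all the values $s(v)$ are bounded. So they are bounded together with their derivatives, uniformly in $T$. On the same set, $s'(\pm iT)=O(1/T)$, and $\partial_vs[v',v]=O(1/T)$ if $v$ or $v'$ is $\pm iT$. By \eqref{eq:infty}, the terms $k=2,3$ of \eqref{eq:three} tend to $0$ as $T\to\infty$, and the term $k=1$ tends to $\E\,\mathcal L_wF$.
\end{proof}

\subsubsection{Identification of the limit.}\label{sec:end}
For $k\geq1$, apply Lemma~\ref{lem:loop} with $\mathcal W=\{w,\bar w\}$ to
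\[
F=\overline{s(w)}^{\,2}\,(1+|s(w)|^2)^{k/2-2}\,\varphi(|s(w)|/L).
\]
By \eqref{eq:harnack}, all terms of $\mathcal L_wF$ other than $s(w)^2F$ are $O((1+|s(w)|)^{k-1})$, uniformly in $L$. Letting $L\to\infty$ gives $\E|s(w)|^k\leq C\,\E(1+|s(w)|)^{k-1}$. By induction, all moments are finite.

By dominated convergence, Lemma~\ref{lem:loop} then extends to $F=F_0(p)\prod_js(w_j)$. Since $F_0$ is arbitrary, the resulting equations hold conditionally on almost every $p$, first for rational points and then for all points by continuity. So, given $p$, the function $s(\cdot/\pi\rho)/(\pi\rho)$ solves the equations of Theorem~\ref{thm:BH}. Locally uniform convergence of Nevanlinna functions implies vague convergence of their measures, so the measure of $s$ is a point configuration. We conclude that
\begin{equation}\label{eq:sine}
(p,\Xi_{n,E})\to(p,\Sine(\rho))\quad\text{in law},
\end{equation}
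for every sequence of uniformly bounded densities on $\mathcal S_N$.

\emph{Proof of (U3).} The density exists by Lemma~\ref{lem:bracket}. The first limit follows from Lemma~\ref{lem:local} and Scheff\'e's lemma. If the second one fails, then there are $N$, $\epsilon>0$ and a sign such that
\[
\pm\big(\E f(\Xi_{n,E})-\E f(\Sine(\rho(E)))\big)>\epsilon
\]
holds, along a subsequence, on subsets of $\mathcal S_N$ of measure at least $\epsilon$. The uniform densities on these subsets contradict \eqref{eq:sine}.

\emph{Proof of (U1).} Put $f_i=f(\mathsf s_i,\dots,\mathsf s_{i+k-1})-\mathrm{GOE}(f)$ for $i\leq n-k$, and $f_i=0$ otherwise. We may assume $|f_i|\leq1$. For fixed $L$ and deterministic $E$, let
\[
\mathcal F_n(E)=\frac1L\sum_if_i\,\one\{0\leq n(\lambda_i-E)\leq L\},\qquad\mathcal N_n(E)=\frac1L\,\Xi_{n,E}([0,L]).
\]
Then $\int\mathcal F_n\,dE=n^{-1}\sum_if_i$, $\int\mathcal N_n\,dE=1$ and $|\mathcal F_n|\leq\mathcal N_n$. If $\lambda_i-E=O(1/n)$, the ratio of $\Im M(\lambda_i+i\eta_n)$ to $\Im M(E+i\eta_n)$ tends to $1$. So Lemma~\ref{lem:local} and \eqref{eq:sine} show that, for $E$ uniform on $\mathcal S_N$, the pair $(\mathcal F_n,\mathcal N_n)$ converges in law. Its limit $(\mathcal F,\mathcal N)$ is formed in the same way from $\Sine(\rho(E))$, with the gaps multiplied by $\rho(E)$. In particular,
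\[
\lim_{N,t\to\infty}\ \lim_n\int_{\mathcal S_N}\E\min(\mathcal N_n,t)\,dE=\int\rho\,dE=1 .
\]
Hence the energies outside $\mathcal S_N$ and the excess of $\mathcal N_n$ over $t$ are negligible, and
\[
\limsup_n\E\Big|\frac1n\sum_if_i\Big|\leq\int_{\mathcal S}\E|\mathcal F(E)|\,dE .
\]
The integrand is at most $\rho(E)$. It tends to $0$ as $L\to\infty$ by the ergodic theorem, since $\Sine$ is ergodic (it is even tail trivial \cite{ASu}). This proves (U1). Together with Lemma~\ref{lem:UI}, the proof of Theorem~\ref{thm:res} is complete.\qed

\appendix
\section{Reduction to a deterministic global limit}

\begin{lemma}\label{lem:reduction}
It suffices to prove Theorem~\ref{thm:res} along subsequences on which \eqref{eq:det} holds.
\end{lemma}
\begin{proof}
Each convergence statement in (U1)--(U3) has the form $\mathcal E_n\to0$, where $\mathcal E_n\in[0,1]$ is a convex function of the law of $\omega$. For (U1), take the normalized $L^1$ distance. For (U2), use an arbitrary sequence of thresholds $t_n\to\infty$. Suppose that $\mathcal E_n\geq\epsilon$ along a subsequence. We construct a resamplable ensemble which satisfies \eqref{eq:det} and has $\mathcal E_n\geq\epsilon/2$.

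View $\Lambda_n=(\sigma_n^J)_J$ as a point of the compact metric space of tuples of sub-probability measures on $\R\cup\{\infty\}$. We may assume that it converges in law. A resampling moves $X$ by $O(n^{-1/2})$ in norm, so it moves $\Lambda_n$ by $o(1)$, uniformly. Partition the space into finitely many cells of diameter at most $1/k$ whose boundaries are null for the limit law. Then
\[
\pi_n=n^{-2}\sum_e\Prob\big(\Lambda_n(\omega)\text{ and }\Lambda_n(\omega^e)\text{ lie in different cells}\,\big|\,\omega\big)
\]
tends to $0$ in mean, for each of the $r$ resamplings. This stays true if $k=k_n\to\infty$ slowly enough.

The hypotheses (R1)--(R3) are bounds on the means of countably many nonnegative functions $W_n^{(l)}$ of $\omega$, $l\geq1$. Add the $\pi_n$ to this list. In the case of (U3), also add a bounded distance from $\sigma_n$ to its limit. Choose the approximations in (R3) so that an approximation error in position $l$ of the list has asymptotic mean at most $4^{-l}$. By Markov's inequality, the cells $\mathcal C$ which violate
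\[
\E[W_n^{(l)}\,|\,\Lambda_n\in\mathcal C]\leq2^{l+2}\epsilon^{-1}\,\E W_n^{(l)}
\]
for some $l$ have total probability at most $\epsilon/4$. By convexity, the cells whose conditional law has $\mathcal E_n\geq\epsilon/2$ have total probability at least $\epsilon/2$. So we can pick a cell $\mathcal C_n$ of the second kind which is not of the first.

Condition $\omega$ on $\Lambda_n\in\mathcal C_n$, and reject every resampling that leaves $\mathcal C_n$. The pairs remain exchangeable, and the sums of squared increments in (R3) do not increase through rejection. Rejection changes $\xi_e$ and $d_e$ by amounts whose squares sum to $O(n^2\pi_n)$. So the new ensemble is resamplable. As the diameter of $\mathcal C_n$ tends to $0$, compactness gives \eqref{eq:det} along a subsequence, with no mass at infinity by (R1).

In the case of (U3), the new ensemble has the same limit of $\sigma_n$. The same construction, without the condition on $\mathcal E_n$, therefore also reduces the existence of the density to the case \eqref{eq:det}.
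\end{proof}

\section{Auxiliary Lemma}

\begin{lemma}\label{lem:aux}
Let $E$ be standard Cauchy distributed and $t>0$.
\begin{enumerate}[a)]
\item If $f$ is the Stieltjes transform of a real measure of total variation $V$, then $\Prob(|f(E+w)|>t)\leq CV/t$ for all $w\in\C\setminus\R$.
\item If $f$ is bounded and holomorphic on $\{\Im z>-\eta\}$ for some $\eta>0$, then $\Prob(|f(E)|>t)\leq C(|f(i)|+\E|\Im f(E)|)/t$.
\item If $G$ is the resolvent of a real symmetric matrix $X$ at $E+i\eta$ with $\eta>0$, then for all $\psi\in\R^n$,
\[
\int\Big|\frac{it}{G_{xx}+it}\,\psi^TG\be_x\Big|^2dE\leq\pi t\,|\psi|^2 .
\]
\end{enumerate}
The constants are absolute.
\end{lemma}
\begin{proof}
Parts a) and b) are Kolmogorov's weak type inequality for conjugate functions, on the line and on the disc \cite{Koosis}. Part c) is a smoothness estimate in the sense of Kato \cite{Kato}. With $X_t=X-it^{-1}\be_x\be_x^T$, the expression inside the modulus is $\be_x^T(X_t-E-i\eta)^{-1}\psi$. The vector $\psi_s=\exp(-isX_t)\psi$ satisfies $\frac d{ds}|\psi_s|^2=-2t^{-1}|\psi_s(x)|^2$. So, by Plancherel's theorem, the integral is at most $2\pi\int_0^\infty|\psi_s(x)|^2ds\leq\pi t|\psi|^2$.
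\end{proof}

\end{document}
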